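\documentclass{amsart}
\usepackage{amssymb,esint,hyperref}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Sym{\mathbb{S}}
\newcommand\NT{\widetilde N}
\newcommand\HL{\mathcal{M}}
\newcommand\E{\mathcal{E}}
\newcommand\DD{\mathfrak{D}}
\newcommand\Neu{\mathrm{M}_A^\Omega}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\re{Re}

\begin{document}

\title[The higher order Neumann problem in Lipschitz domains]{Nontangential estimates and the Neumann problem for higher order elliptic systems in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
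We solve the Neumann problem, with nontangential estimates, for self-adjoint elliptic systems of any order with bounded measurable $t$-independent coefficients above an arbitrary Lipschitz graph in $\R^{n+1}$. The data lie in $L^p$ or $H^p$, where $\frac{2n}{n+2}-\varepsilon<p<2+\varepsilon$, or in the dual range of negative Sobolev spaces. For $p>1$ we also treat bounded Lipschitz domains. Examples show that the range of $p$ cannot be enlarged, and that the ellipticity hypothesis cannot be weakened to coercivity of the form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $m\geq1$ and $n\geq 1$, and let
\begin{equation}
Lu=(-1)^m\Div^m(A\nabla^m u)
\end{equation}
be a system of order $2m$ acting on $\CC^N$-valued functions of $(x,t)\in\R^n\times\R$. The coefficients are bounded, measurable and independent of $t$. This paper concerns the Neumann problem
\begin{equation}\label{eqn:N}
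Lu=0\text{ in }\Omega,\qquad \Neu u\ni g,\qquad \|\NT(\nabla^mu)\|_{L^p}\leq C\|g\|_{H^p},
\end{equation}
and the rough Neumann problem
\begin{equation}\label{eqn:rough}
Lv=0\text{ in }\Omega,\qquad \Neu v\ni -\Div h,\qquad \|\NT(\nabla^{m-1}v)\|_{L^{p'}}\leq C\|h\|_{L^{p'}}.
\end{equation}
Here $\Neu$ is the Neumann boundary operator and $\NT$ is the modified nontangential maximal operator; see Section~\ref{sec:dfn}. The space $H^p$ is the real Hardy space if $p\leq1$ and is $L^p$ if $p>1$, and $1/p+1/p'=1$.

Barton, Hofmann and Mayboroda \cite{BHM} proved these two estimates for a single self-adjoint equation, with $p=2$ and $\Omega=\R^{n+1}_+$. We will prove them for systems, in Lipschitz domains, and for the best possible range of $p$.

\subsection{Solutions to the Neumann problem}

For the Laplacian in a Lipschitz domain, the problem \eqref{eqn:N} was solved by Jerison and Kenig \cite{JK81} for $p=2$ and by Dahlberg and Kenig \cite{DK87} for $1\leq p<2+\varepsilon$. Kenig and Pipher \cite{KP93} treated rough real symmetric coefficients. For second order systems, see \cite{DKV88,She07} in the constant coefficient case and \cite{AAM10,AM14} in the $t$-independent case. Self-adjointness cannot be dropped, even if $m=1$; see \cite{KR09,Mou26}.

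If $m=1$, flattening a Lipschitz graph preserves the class of $t$-independent operators. If $m\geq2$ it does not, because a bi-Lipschitz map need not preserve $W^{m,2}$. The higher order theory has therefore developed along two separate lines.

In Lipschitz domains, the biharmonic problem was solved by Verchota \cite{Ver05} for $p$ near $2$, and by Shen \cite{She07} for $n\geq3$ and $\frac{2n}{n+2}-\varepsilon<p<2$. For other constant coefficient operators see \cite{Ver10,Ver14}. The general constant coefficient $L^2$ problem is recorded as open in \cite{BHM}.

For variable coefficients, the $L^2$ theory in the half space is due to \cite{BHM18,BHM}. Barton \cite{Bar19,Bar20} extended it to $\max(1,\frac{2n}{n+2}-\varepsilon)<p<2$, again for a single equation in the half space, and noted in \cite{Bar20} that the sharp range of $p$ was unknown. To our knowledge these are the strongest earlier results.

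\begin{defn}
We say that $(\Omega,A)$ is a \emph{graph pair} if $\Omega=\{(x,t):t>\phi(x)\}$ with $\|\nabla\phi\|_{L^\infty}\leq M$, if $A=A(x)$ is self-adjoint with $\|A\|_{L^\infty}\leq\Lambda$, and if there is a $\lambda>0$ such that
\begin{equation}\label{eqn:slices}
\int_{\R^n}\langle\nabla^m\varphi,A\nabla^m\varphi\rangle(x,\phi(x))\,dx\geq\lambda\int_{\R^n}|\nabla^m\varphi(x,\phi(x))|^2\,dx
\end{equation}
for all $\varphi\in C_0^\infty(\R^{n+1};\CC^N)$.
\end{defn}

If $\phi=0$, then \eqref{eqn:slices} is the ellipticity condition of \cite{BHM}. If $A\geq\lambda I$ pointwise, then it holds for every $\phi$. No smallness of $M$ is assumed.

\begin{thm}\label{thm:graph}
Let $(\Omega,A)$ be a graph pair. There is an $\varepsilon>0$, depending only on $n,m,N,\lambda,\Lambda,M$, such that the following hold whenever
\[\frac{2n}{n+2}-\varepsilon<p<2+\varepsilon.\]
\begin{enumerate}
\item[(a)] For every $g\in H^p(\R^n)$, the problem \eqref{eqn:N} has a solution. Up to polynomials of degree at most $m-1$, it is the only solution with Neumann data $g$ and with $\NT(\nabla^mu)\in L^p$.
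\item[(b)] If $p>1$, then for every $h\in L^{p'}(\R^n)$ the problem \eqref{eqn:rough} has a solution.
\end{enumerate}
The constant $C$ depends only on $p$ and the same parameters. If $g$ is bounded, compactly supported and of mean zero, or if $h\in C_0^\infty$, then these solutions are the variational solutions.
\end{thm}

\begin{thm}\label{thm:bounded}
Let $\Omega\subset\R^{n+1}$ be a bounded Lipschitz domain. Let $A$ be bounded and self-adjoint, with $\int_\Omega\langle\nabla^mu,A\nabla^mu\rangle\geq\lambda\int_\Omega|\nabla^mu|^2$ for all $u\in W^{m,2}(\Omega)$. Suppose that near each boundary point, after a rigid motion, $(\Omega,A)$ coincides with a graph pair.

Then there is an $\varepsilon>0$ such that, if $\max(1,\frac{2n}{n+2}-\varepsilon)<p<2+\varepsilon$, conclusion \textup{(a)} holds for all $g\in L^p(\partial\Omega)$ of mean zero, and conclusion \textup{(b)} holds for all tangential $h\in L^{p'}(\partial\Omega)$.
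\end{thm}

In particular, Theorem~\ref{thm:bounded} applies to every constant positive definite $A$, of any order, in every bounded Lipschitz domain.

One may ask whether the range of $p$ can be enlarged, and whether \eqref{eqn:slices} can be replaced by the G\r{a}rding inequality in $\Omega$, which is all that the variational theory needs. Both answers are negative, already in the setting of \cite{BHM}.

\begin{thm}\label{thm:sharp}
Let $\Omega=\R^{n+1}_+$ and $N=1$. In each of the following cases there are bounded real symmetric $t$-independent coefficients $A$, and a bounded compactly supported $g$ of mean zero, such that no solution with Neumann data $g$ has $\NT(\nabla^mu)\in L^p$.
\begin{enumerate}
\item[(a)] $m\geq2$, $n\geq2$, $\frac{2n}{n+3}<p<\frac{2n}{n+2}$, and $A$ is uniformly positive definite.
\item[(b)] $m=2$, $n=1$, $p\in(\frac12,\frac23)\cup(2,\infty)$, and $A$ is uniformly positive definite.
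\item[(c)] $m=2$, $n=1$, $p=2$, and $\int_\Omega\langle\nabla^2u,A\nabla^2u\rangle\geq\lambda\int_\Omega|\nabla^2u|^2$ for some $\lambda>0$ and all $u\in\dot W^{2,2}(\Omega)$.
\end{enumerate}
\end{thm}

We do not prove area integral estimates, which are known in the half space \cite{BHM18,Bar19,Bar20}, or uniqueness for the problem \eqref{eqn:rough}. Coercive forms that satisfy \eqref{eqn:slices} only with $\lambda=0$ are covered by none of the three theorems.

\subsection{Estimates in terms of Cauchy data}

The earlier variable coefficient results rest on bounds for layer potentials, which in turn rest on square function estimates of Kato type. For $m\geq2$ those estimates have been proved only for flat boundaries. We avoid them by proving, for variational solutions, the pointwise inequality
\begin{equation}\label{eqn:pointwise}
\NT(\nabla^mu)\leq C\,\HL\bigl(|g|^q+|\nabla\Tr u|^q\bigr)^{1/q}
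\end{equation}
for some $q<2$. Here $\HL$ is the Hardy--Littlewood maximal operator and $\Tr u$ is the boundary value of $\nabla^{m-1}u$.

The idea is that a pole placed below $\partial\Omega$ contributes nothing to Green's formula. We may therefore replace the kernel by a vertical finite difference of high order. Since $A$ is $t$-independent, this difference decays as fast as we like. Thus no singular integral on $\partial\Omega$ appears. A Rellich inequality then bounds $\nabla\Tr u$ by $g$.

The decay gained from repeated $t$-derivatives is familiar from \cite{AAAHK11,BHM}. For $m=1$, an $L^2$ version of \eqref{eqn:pointwise} is proved in \cite{AA11} by functional calculus. Our Rellich inequality is a local form of those of \cite{JK81,KP93,BHM18}, proved by translations in the manner of Savar\'e \cite{Sav98}. The passage to $p<2$ follows Shen \cite{She05,She07} and Barton \cite{Bar19,Bar20}.

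\subsection{Outline}

Sections~\ref{sec:dfn} and~\ref{sec:prelim} contain definitions and standard estimates. We prove \eqref{eqn:pointwise} in Section~\ref{sec:cauchy} and derive local boundary estimates in Section~\ref{sec:local}. Theorems~\ref{thm:graph}, \ref{thm:bounded} and~\ref{thm:sharp} are proved in Sections~\ref{sec:graph}, \ref{sec:bounded} and~\ref{sec:examples}, respectively.

\section{Definitions}\label{sec:dfn}

Through Section~\ref{sec:graph}, $(\Omega,A)$ is a graph pair. Constants depend only on $n,m,N,\lambda,\Lambda,M$ and the exponents involved. Unless otherwise stated, polynomials have degree at most $m-1$. We write $\HL_qf=\HL(|f|^q)^{1/q}$.

\subsection{Tensors and elliptic operators}

Let $\Sym^k$ be the space of symmetric $k$-tensors on $\R^{n+1}$ with entries in $\CC^N$. Then $\nabla^ku$ takes values in $\Sym^k$, and $A(x)$ acts on $\Sym^m$. Inner products are conjugate linear in the first variable. If $F\in\Sym^m$, then $F_j\in\Sym^{m-1}$ is obtained by setting the first index equal to $j$. Let
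\[a(u,\varphi)=\int_\Omega\langle\nabla^m\varphi,A\nabla^mu\rangle.\]
The equation $Lu=0$ is understood weakly, for $u\in W^{m,2}_{loc}$. If $\zeta$ is smooth and real, let $[\nabla^m,\zeta]u=\nabla^m(\zeta u)-\zeta\nabla^mu$, which involves at most $m-1$ derivatives of $u$. Then $a(\zeta u,\varphi)=a(u,\zeta\varphi)+\mathcal C_\zeta(u,\varphi)$, where
\begin{equation}\label{eqn:commutator}
\mathcal C_\zeta(u,\varphi)=\int_\Omega\langle\nabla^m\varphi,A[\nabla^m,\zeta]u\rangle-\int_\Omega\langle[\nabla^m,\zeta]\varphi,A\nabla^mu\rangle.
\end{equation}

\subsection{Nontangential maximal functions}

Let $[x,s]=(x,\phi(x)+s)$. The map $(x,s)\mapsto[x,s]$ is bi-Lipschitz and preserves measure, and $\partial_s=\partial_t$. We write $F(s)$ for the function $x\mapsto F[x,s]$. Let $e=e_{n+1}$ and $\tau_\delta u(X)=u(X+\delta e)$. If $Q\subset\R^n$ is a cube of side length $\ell(Q)$, let
\[T_Q=\{[x,s]:x\in Q,\ 0<s<\ell(Q)\},\qquad W_Q=\{[x,s]:x\in Q,\ \ell(Q)<s<2\ell(Q)\}.\]
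We set
\[\NT_\rho F(x)=\sup\Bigl\{\Bigl(\fint_{W_Q}|F|^2\Bigr)^{1/2}:Q\ni x,\ \ell(Q)\leq\rho\Bigr\},\qquad \NT=\NT_\infty.\]
By the usual change of aperture, the $L^p$ norm of $\NT F$ is comparable to that of the maximal function of \cite{KP93}. In a bounded domain we use the latter. Its norm is comparable to the sum of the norms of truncated maximal functions in finitely many charts and the $L^2$ norm of $F$ on a suitable compact subset of $\Omega$.

\subsection{Boundary values}

Let $\Tr u(x)=\nabla^{m-1}u[x,0]$. If $u\in W^{m,2}(T_Q)$, then $\nabla^{m-1}u(s)\to\Tr u$ in $L^2(Q)$ as $s\to0$. Averaging in $s$ and taking weak limits, we have for $1<p<\infty$
\begin{equation}\label{eqn:trace}
|\Tr u|\leq\NT(\nabla^{m-1}u),\qquad
\|\nabla\Tr u\|_{L^p(Q)}^p\leq C\liminf_{\delta\to0}\fint_0^\delta\|\nabla^mu(s)\|^p_{L^p(Q)}\,ds.
\end{equation}

If $\nabla^mu$ is locally integrable up to the boundary, then $\Neu u\ni g$ means that
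\begin{equation}\label{eqn:data}
a(u,\varphi)=\int_{\R^n}\langle\Tr\varphi,g\rangle\,dx\qquad\text{for all }\varphi\in C_0^\infty(\R^{n+1}).
\end{equation}
Since $\Tr\varphi$ is Lipschitz and compactly supported, the right side makes sense for $g\in H^p$ if $p>n/(n+1)$. We say that $u$ \emph{has data $g$ on $Q$} if \eqref{eqn:data} holds whenever $\supp\varphi\cap\Omega\subset T_Q$ and $\varphi$ vanishes near the top and sides of $T_Q$. This includes the equation $Lu=0$ in $T_Q$.

In the rough problem $\nabla^mv$ need not be integrable near the boundary, and $\Neu v\ni-\Div h$ means that
\begin{equation}\label{eqn:pv}
\lim_{\delta\to0}\int_\Omega\min\Bigl(1,\frac{\dist(X,\partial\Omega)}\delta\Bigr)\langle\nabla^m\varphi,A\nabla^mv\rangle\,dX=\int_{\R^n}\langle\nabla\Tr\varphi,h\rangle\,dx
\end{equation}
for all $\varphi\in C_0^\infty(\R^{n+1})$. In a bounded domain, the right sides of \eqref{eqn:data} and \eqref{eqn:pv} are taken with surface measure and the tangential gradient.

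Test functions are dense in $\dot W^{m,2}(\Omega)$ modulo polynomials. Translating \eqref{eqn:slices} vertically and integrating, we obtain
\begin{equation}\label{eqn:slab}
\int_{\{0<s<\delta\}}\langle\nabla^mw,A\nabla^mw\rangle\geq\lambda\int_{\{0<s<\delta\}}|\nabla^mw|^2
\end{equation}
for $w\in\dot W^{m,2}(\Omega)$ and $0<\delta\leq\infty$. In the same way we obtain the G\r{a}rding inequality in $\R^{n+1}$.

Let $\DD$ be the set of bounded, compactly supported $g$ of mean zero. If $g\in\DD$, the right side of \eqref{eqn:data} is bounded on $\dot W^{m,2}(\Omega)$ by the trace and Poincar\'e inequalities. The \emph{variational solution} $u_g\in\dot W^{m,2}(\Omega)$ is then given by the Lax--Milgram lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Regularity results}

\begin{lem}\label{lem:interior}
There is a $p_0>2$ with the following properties. If $Lu=0$ in $2B$, where $B$ is a ball of radius $r$, then for all $j\geq0$,
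\begin{equation}\label{eqn:interior}
r^j\Bigl(\fint_B|\partial_t^j\nabla^mu|^{p_0}\Bigr)^{1/p_0}\leq C_j\fint_{2B}|\nabla^mu|.
\end{equation}
If $H\in L^2\cap L^{p_0}(\R^{n+1})$, and $w\in\dot W^{m,2}(\R^{n+1})$ solves $Lw=(-1)^m\Div^mH$, then $\|\nabla^mw\|_{L^{p_0}}\leq C\|H\|_{L^{p_0}}$.
\end{lem}

The case $j=0$ is the Meyers inequality for higher order systems \cite[Theorem~24]{Bar16}. The last assertion follows from the inhomogeneous form of that theorem by letting the radius tend to infinity. The case $j\geq1$ follows from the Caccioppoli inequality \cite[Section~3]{Bar16} applied to vertical difference quotients, which are again solutions.

\begin{lem}\label{lem:cacc}
If $u\in W^{m,2}(T_{2Q})$ has data $0$ on $2Q$, then
\[\int_{T_Q}|\nabla^mu|^2\leq C\ell(Q)^{-2}\int_{T_{2Q}}|\nabla^{m-1}u|^2.\]
\end{lem}

This is the Neumann Caccioppoli inequality of \cite[Section~3]{Bar16} combined with the Poincar\'e inequality. One tests the equation with $\zeta^{2m}(u-P)$, where $\deg P\leq m-2$, and applies \eqref{eqn:slab} to $\zeta^m(u-P)$.

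\subsection{Nontangential bounds}

\begin{lem}\label{lem:whitney}
Let $Q$ be a cube and let $\ell=\ell(Q)$.
\begin{enumerate}
\item[(a)] If $1\leq r\leq2$ and $p>nr/(n+1)$, then $(\fint_{T_Q}|F|^r)^{1/r}\leq C(\fint_Q(\NT_\ell F)^p)^{1/p}$.
\item[(b)] If $x\in Q$ and $\ell\leq\rho\leq\infty$, then $\NT_\rho F(x)\leq\NT_\ell F(x)+C\fint_{3Q}\NT_\rho F$.
\item[(c)] If $Lu=0$ in $T_{5Q}$, $0<p\leq r\leq p_0$ and $0<s\leq\ell$, then
\[\Bigl(\fint_Q|\nabla^mu(s)|^r\Bigr)^{1/r}\leq C(s/\ell)^{n/r-n/p}\Bigl(\fint_{3Q}\NT_\ell(\nabla^mu)^p\Bigr)^{1/p}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell=1$ and $F_R=(\fint_{W_R}|F|^2)^{1/2}$. In (a) we may assume $p\leq r$. Summing over the dyadic subcubes $R\subset Q$ of side $\sigma$, we have
\begin{equation}\label{eqn:sum}
\Bigl(\sum_RF_R^r\Bigr)^{1/r}\leq\Bigl(\sum_RF_R^p\Bigr)^{1/p}\leq\sigma^{-n/p}\|\NT_1F\|_{L^p(Q)}.
\end{equation}
So the $L^r$ norm of $F$ on $\bigcup_RW_R$ is at most $\sigma^{(n+1)/r-n/p}\|\NT_1F\|_{L^p(Q)}$. Summing over $\sigma$ gives (a).

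A cube $R\ni x$ with $\ell(R)\geq1$ satisfies $|R\cap3Q|\geq1$. This gives (b).

For (c), let $F=\nabla^mu$ and $\sigma<s\leq2\sigma$. By \eqref{eqn:interior} with $j=0,1$ and the Sobolev inequality in the variable $s$, $(\fint_R|F(s)|^r)^{1/r}$ is bounded by a bounded sum of averages $F_{R'}$ over neighboring dyadic cubes $R'\subset3Q$ of comparable size. Now apply \eqref{eqn:sum}.
\end{proof}

\subsection{Real variable lemmas}

The first is the local Gehring lemma; see \cite[Proposition~6.1]{Iwa98}. A covering argument allows any dilation factor $K$.

\begin{lem}\label{lem:gehring}
Let $1\leq r<2$ and $K>1$. Suppose that $G,g\in L^2(Q_0)$ are nonnegative and that
\[\Bigl(\fint_QG^2\Bigr)^{1/2}\leq C_0\Bigl(\fint_{KQ}G^r\Bigr)^{1/r}+C_0\Bigl(\fint_{KQ}g^2\Bigr)^{1/2}\quad\text{whenever }KQ\subset Q_0.\]
Then there is a $p_1>2$, depending only on $n,r,K,C_0$, such that for $2\leq p\leq p_1$,
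\[\Bigl(\fint_{\frac12Q_0}G^p\Bigr)^{1/p}\leq C\Bigl(\fint_{Q_0}G^2\Bigr)^{1/2}+C\Bigl(\fint_{Q_0}g^p\Bigr)^{1/p}.\]
\end{lem}

The second is due to Shen \cite[Theorem~3.1]{She05}; for this form see \cite[Theorem~2.3]{AC05}.

\begin{lem}\label{lem:shen}
Let $T$ be sublinear and bounded on $L^2(\R^n)$, and let $r>2$ and $K>1$. Suppose that $(\fint_Q|Th|^r)^{1/r}\leq C_0(\fint_{KQ}|Th|^2)^{1/2}$ whenever $h\in L^2$ vanishes on $2KQ$. Then $T$ is bounded on $L^p$ for $2<p<r$.
\end{lem}

\section{Estimates in terms of Cauchy data}\label{sec:cauchy}

Let $q_0=p_0'$. In this section $q$ is any exponent with
\begin{equation}\label{eqn:q}
1<q\leq q_0,\qquad 1/q<1/q_0+1/n.
\end{equation}
We normalize $\phi(0)=0$ and fix a large $\rho=\rho(n,M)$. We call $H:\R^{n+1}\to\Sym^m$ \emph{admissible} if
\[\supp H\subset B(0,\rho),\qquad\|H\|_{L^{p_0}}+\|\partial_tH\|_{L^{p_0}}\leq1.\]
The support of $H$ may meet $\partial\Omega$.

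\subsection{Rapidly decaying test functions}

\begin{lem}\label{lem:kernel}
Let $H$ be admissible and let $J\geq1$ be an integer. There are a function $w$ and $\Sym^{m-1}$-valued functions $\Psi_{ij}=-\Psi_{ji}$, $1\leq i,j\leq n+1$, such that
\begin{equation}\label{eqn:decomposition}
\langle H,F\rangle=\langle\nabla^mw,AF\rangle+\sum_{i,j}\langle\partial_i\Psi_{ij},F_j\rangle
\end{equation}
almost everywhere in $\Omega$, for all $F\in\Sym^m$. Moreover, $\Phi=(w,\nabla w,\dots,\nabla^mw,\Psi,\nabla\Psi)$ satisfies
\begin{equation}\label{eqn:decay}
\|\Phi\|_{L^{p_0}(|X|>d)}+\|\partial_t\Phi\|_{L^{p_0}(|X|>d)}\leq C_J(1+d)^{-J}\qquad\text{for all }d\geq0.
\end{equation}
\end{lem}

\begin{proof}
Let $w_0\in\dot W^{m,2}(\R^{n+1})$ solve $Lw_0=(-1)^m\Div^mH$, and let $Y=H-A\nabla^mw_0$. Then $Y\in L^2\cap L^{p_0}$, and $\widehat Y(\xi)$ is orthogonal to $\xi^{\otimes m}c$ for every $c\in\CC^N$.

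For $\xi\neq0$ and $F\in\Sym^m$, let $\Gamma(\xi)F=\frac12(\xi_iF_j-\xi_jF_i)_{i,j}$. If $\Gamma(\xi)F=0$, then $F=\xi\otimes F'$, and so by symmetry $F=\xi^{\otimes m}c$. Thus $\Gamma(\xi)$ has constant rank, and $\widehat Y(\xi)$ lies in the range of $\Gamma(\xi)^*$. The pseudoinverse of $\Gamma(\xi)^*$ is smooth in $\xi\neq0$ and homogeneous of degree $-1$. Applying it to $-i\widehat Y$ gives an antisymmetric $\Psi^0\in\dot W^{1,2}(\R^{n+1})$ with
\[\langle Y,F\rangle=\sum_{i,j}\langle\partial_i\Psi^0_{ij},F_j\rangle,\qquad\nabla\Psi^0=\mathcal TY,\]
where $\mathcal T$ is a Fourier multiplier whose symbol is smooth and homogeneous of degree zero. So \eqref{eqn:decomposition} holds in all of $\R^{n+1}$ for $(w_0,\Psi^0)$.

Let $Z=(\nabla^mw_0,\nabla\Psi^0)$. The map $H\mapsto Z$ is bounded for the $L^{p_0}$ norm and commutes with vertical translations. Hence $\|Z\|_{L^{p_0}}+\|\partial_tZ\|_{L^{p_0}}\leq C$. We claim that
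\begin{equation}\label{eqn:Z}
\|\partial_t^jZ\|_{L^{p_0}(|X|>d)}\leq C_jd^{-j}\qquad\text{for }d\geq4\rho,\ j\geq1.
\end{equation}
Let $B=B(X_0,d/8)$, where $|X_0|\approx d$ and $|X_0|\geq d$. Then $H=0$ in $4B$. By \eqref{eqn:interior}, $\partial_t^j\nabla^mw_0$ and $\partial_t^jY$ have norm at most $C_jd^{-j}$ in $L^{p_0}(2B)$, for every $j\geq0$. Let $\theta\in C_0^\infty(2B)$ be a standard cutoff equal to $1$ in $\frac32B$. Then $\partial_t^j\mathcal T(\theta Y)=\mathcal T\partial_t^j(\theta Y)$ has $L^{p_0}$ norm at most $C_jd^{-j}$. For $X\in B$, the kernel bounds for $\mathcal T$ give
\[|\partial_t^j\mathcal T((1-\theta)Y)(X)|\leq C_j\int_{|X-X'|>d/16}\frac{|Y(X')|\,dX'}{|X-X'|^{n+1+j}}\leq C_jd^{-j-(n+1)/p_0}.\]
Covering dyadic annuli by such balls and summing proves \eqref{eqn:Z}.

Now let $b=(M+2)\rho$ and
\[Df=f-\tau_bf=-\int_0^b\tau_\sigma\partial_tf\,d\sigma.\]
For $k\geq1$, the support of $\tau_{kb}H$ lies below $\partial\Omega$. Therefore $D^{m+J}H=H$ in $\Omega$. Since $D$ commutes with $A$, the identity \eqref{eqn:decomposition} holds in $\Omega$ for
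\[w=D^{m+J}w_0,\qquad\Psi=D^{m+J}\Psi^0.\]
By the integral formula for $D$, each of $D^m\nabla^lw_0$ ($0\leq l\leq m$), $D^m\Psi^0$ and $D^m\nabla\Psi^0$ is a superposition of translates of components of $Z$, with bounded shifts and bounded total mass. This gives \eqref{eqn:decay} for bounded $d$. The remaining factor $D^J$ turns $Z$ into a superposition of translates of $\partial_t^JZ$, so \eqref{eqn:Z} gives \eqref{eqn:decay} for large $d$.
\end{proof}

\subsection{Green's formula}

\begin{lem}\label{lem:green}
There is an $R_0$ such that the following hold for all admissible $H$.
\begin{enumerate}
\item[(a)] Let $Q$ be centered at $0$ with $\ell(Q)=R\geq R_0$. If $u\in W^{m,2}(T_Q)$ has data $g\in L^2(Q)$ on $Q$ and $\nabla\Tr u\in L^2(Q)$, then
\[\Bigl|\int_\Omega\langle H,\nabla^mu\rangle\Bigr|\leq C\HL_q\bigl(\mathbf 1_Q(|g|+|\nabla\Tr u|)\bigr)(0)+\frac CR\Bigl(\fint_{T_Q}|\nabla^mu|^2\Bigr)^{1/2}.\]
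\item[(b)] If $h\in C_0^\infty(\R^n)$ and $u=u_{-\Div h}$, with any additive normalization, then
\[\Bigl|\int_\Omega\langle H,\nabla^mu\rangle\Bigr|\leq C\HL_{q_0}(|h|+|\Tr u|)(0).\]
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:kernel} with $J=n+2$. By \eqref{eqn:decay} and the Sobolev inequality in $s$, the function $\Phi(0)$ has norm at most $C(1+d)^{-J}$ in $L^{p_0}(|x|>d)$. The boundary values of $\Psi$ and of $\nabla^lw$, $l\leq m-1$, have gradients bounded by $C|\Phi(0)|$. So they obey the same bound in $W^{1,p_0}(|x|>d)$. By \eqref{eqn:q} and the Sobolev inequality on unit cubes of $\R^n$, they also obey it in $L^{q'}(|x|>d)$.

Let $\zeta\in C_0^\infty(B(0,cR))$ equal $1$ in $B(0,cR/2)$, where $c=c(n,M)$ is small. If $R_0$ is large, then $\zeta=1$ on $\supp H$ and the derivatives of $\zeta$ are bounded. Let $U=\nabla^{m-1}u$ and $f=\Tr u$. Take $F=\nabla^mu$ in \eqref{eqn:decomposition}, multiply by $\zeta$ and integrate. We find that
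\begin{equation}\label{eqn:green}
\int_\Omega\langle H,\nabla^mu\rangle=a(u,\zeta w)+\sum_{i,j}\int_\Omega\langle\partial_i(\zeta\Psi_{ij}),\partial_jU\rangle+\mathcal R,
\end{equation}
where $\mathcal R$ collects the terms in which $\zeta$ is differentiated. By \eqref{eqn:decay},
\[|\mathcal R|\leq CR^{-J}\|\nabla^mu\|_{L^{q_0}(T_Q)}\leq\frac CR\Bigl(\fint_{T_Q}|\nabla^mu|^2\Bigr)^{1/2}.\]

The sum in \eqref{eqn:green} is a boundary term, because $\Psi$ is antisymmetric. Let $\nu$ be the outward normal. We have $(\nu_j\partial_i-\nu_i\partial_j)\,d\sigma=b_{ij}\cdot\nabla_x\,dx$ on $\partial\Omega$, where
\[b_{ij}=(\partial_j\phi)e_i-(\partial_i\phi)e_j,\qquad b_{i,n+1}=-b_{n+1,i}=-e_i\qquad(i,j\leq n),\]
and $b_{n+1,n+1}=0$. These vector fields are bounded and divergence free. By the divergence theorem, the sum equals
\begin{equation}\label{eqn:null}
\frac12\sum_{i,j}\int_{\R^n}\langle b_{ij}\cdot\nabla_x((\zeta\Psi_{ij})(0)),f\rangle\,dx
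=-\frac12\sum_{i,j}\int_{\R^n}\langle(\zeta\Psi_{ij})(0),b_{ij}\cdot\nabla f\rangle\,dx,
\end{equation}
where the second form is valid if $\nabla f\in L^2(Q)$. To justify this, mollify $\Psi$. The mollifications converge in a norm that controls the trace of $\nabla\Psi$, since $\partial_t\nabla\Psi\in L^{p_0}$.

In case (a) we have $a(u,\zeta w)=\int\langle\Tr(\zeta w),g\rangle$, and we use the right side of \eqref{eqn:null}. With $z=\mathbf 1_Q(|g|+|\nabla f|)$, both boundary terms are at most
\[C\sum_{k\geq0}2^{-kJ}\|z\|_{L^q(|x|<2^k)}\leq C\HL_qz(0).\]
In case (b) we have $a(u,\zeta w)=\int\langle\nabla\Tr(\zeta w),h\rangle$. We use the left side of \eqref{eqn:null} and the $W^{1,p_0}$ bounds, and let $R\to\infty$.
\end{proof}

\subsection{Pointwise nontangential estimates}

\begin{thm}\label{thm:cauchy}
There is a constant $K_0\geq 3$ such that the following hold.
\begin{enumerate}
\item[(a)] If $u\in W^{m,2}(T_{K_0Q})$ has data $g$ on $K_0Q$, and $g,\nabla\Tr u\in L^2(K_0Q)$, then on $Q$,
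\[\NT_{\ell(Q)}(\nabla^mu)\leq C\HL_q\bigl(\mathbf 1_{K_0Q}(|g|+|\nabla\Tr u|)\bigr)+C\Bigl(\fint_{T_{K_0Q}}|\nabla^mu|^2\Bigr)^{1/2}.\]
\item[(b)] If $h\in C_0^\infty(\R^n)$ and $v=u_{-\Div h}$, then on $\R^n$,
\[\NT(\nabla^{m-1}v)+\NT(s\nabla^mv)\leq C\HL_{q_0}(|h|+|\Tr v|).\]
\end{enumerate}
\end{thm}

\begin{proof}
The hypotheses on $(\Omega,A)$ are invariant under translation and dilation. So it suffices to estimate the average over $W_{Q'}$, where $Q'\ni0$ is a unit cube. We claim that for every solution $u$,
\begin{equation}\label{eqn:testing}
\|\nabla^mu\|_{L^2(W_{Q'})}\leq C\sup_{H\text{ admissible}}\Bigl|\int_\Omega\langle H,\nabla^mu\rangle\Bigr|.
\end{equation}
For $0\leq\sigma\leq1$, the function $u_\sigma=\int_0^\sigma\tau_\theta u\,d\theta$ is a solution, and $u=u_1-\int_0^1\partial_tu_\sigma\,d\sigma$. Let $W^*=\{[y,s]:y\in2Q',\ 1/2<s<3\}$. By \eqref{eqn:interior},
\[\|\nabla^mu\|_{L^2(W_{Q'})}\leq C\sup_\sigma\|\nabla^mu_\sigma\|_{L^{q_0}(W^*)}.\]
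If $G$ is supported in $W^*$ and $\|G\|_{L^{p_0}}\leq1$, then $\int\langle G,\nabla^mu_\sigma\rangle=\int_\Omega\langle H,\nabla^mu\rangle$ with $H=\int_0^\sigma\tau_{-\theta}G\,d\theta$. Since $\partial_tH=G-\tau_{-\sigma}G$, the function $H/3$ is admissible. This proves \eqref{eqn:testing}.

Part (a) follows from \eqref{eqn:testing} and Lemma~\ref{lem:green}(a), with $R=R_0\ell(Q)\geq R_0$ after rescaling. The bound on $\NT(s\nabla^mv)$ follows in the same way from Lemma~\ref{lem:green}(b).

By the Poincar\'e inequality, it remains to bound the mean of $\nabla^{m-1}v$ over $W_{Q'}$. With $\chi(s)=\min(1,2-|s|)_+$, this mean is
\[\int_{Q'}\Tr v+\int_{Q'}\int_0^2\chi(s)\,\partial_t\nabla^{m-1}v[y,s]\,ds\,dy.\]
If $\xi\in\Sym^m$ is a unit tensor, then $\mathbf 1_{Q'}(y)\chi(s)\xi$ is a bounded multiple of an admissible function. So Lemma~\ref{lem:green}(b) applies again.
\end{proof}

Letting $Q$ exhaust $\R^n$ in part (a) gives \eqref{eqn:pointwise}.

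\section{Local boundary estimates}\label{sec:local}

\subsection{The Rellich inequality}

\begin{lem}\label{lem:rellich}
If $u\in W^{m,2}(T_{2Q})$ has data $g\in L^2(2Q)$ on $2Q$, then
\[\fint_Q|\nabla\Tr u|^2\leq C\fint_{2Q}|g|^2+C\fint_{T_{2Q}}|\nabla^mu|^2.\]
\end{lem}

\begin{proof}
Let $\ell(Q)=1$ and $\E=\|g\|_{L^2(2Q)}+\|\nabla^mu\|_{L^2(T_{2Q})}$. Subtracting a polynomial, we may assume that $\|u\|_{W^{m,2}(T_{2Q})}\leq C\E$. Let $\zeta$ be a smooth cutoff with $\zeta=1$ on $T_Q$ and $\supp\zeta\cap\Omega\subset T_{(3/2)Q}$. For $0<\delta<1$, let
\[w=\zeta u,\qquad W=\nabla^mw,\qquad\varphi=\tau_\delta w-w,\qquad I^2=\fint_0^\delta\|W(s)\|_{L^2}^2\,ds.\]
Since $A$ is self-adjoint, $0\leq a(\varphi,\varphi)=a(\tau_\delta w,\tau_\delta w)-a(w,w)-2\re a(w,\varphi)$. By $t$-independence and \eqref{eqn:slab},
\begin{equation}\label{eqn:energy}
\lambda\delta I^2\leq a(w,w)-a(\tau_\delta w,\tau_\delta w)\leq2|a(w,\varphi)|.
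\end{equation}

We have $a(w,\varphi)=\int\langle\Tr(\zeta\varphi),g\rangle+\mathcal C_\zeta(u,\varphi)$. Observe that $\|\varphi\|_{W^{m-1,2}(\Omega)}\leq C\delta\E$ and $\|\Tr\varphi\|_{L^2}\leq\delta I$. The boundary values of the derivatives of $\varphi$ of order at most $m-2$ are controlled by the first of these bounds. So the boundary term is at most $C\delta(I+\E)\E$, and the second integral in \eqref{eqn:commutator} is at most $C\delta\E^2$.

Let $G=A[\nabla^m,\zeta]u$. Then $\|G\|_{L^2}+\|\partial_tG\|_{L^2}\leq C\E$, and so $\sup_s\|G(s)\|_{L^2}\leq C\E$. The first integral in \eqref{eqn:commutator} equals
\[-\int_0^\delta\langle W(s),G(s)\rangle_{L^2}\,ds+\int_\delta^\infty\langle W(s),G(s-\delta)-G(s)\rangle_{L^2}\,ds,\]
and so is also at most $C\delta(I+\E)\E$. By \eqref{eqn:energy}, $I\leq C\E$ uniformly in $\delta$. Now apply \eqref{eqn:trace}.
\end{proof}

\subsection{Higher integrability}

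\begin{thm}\label{thm:local}
There are constants $K$ and $p_1\in(2,p_0]$ with the following property. Let $u\in W^{m,2}(T_{KQ})$ have data $g\in L^2(KQ)$ on $KQ$, and let $\ell=\ell(Q)$. If $2\leq p\leq p_1$, then each of the functions
\[\NT_\ell(\nabla^mu),\qquad\nabla\Tr u,\qquad\nabla^mu(s)\quad(0<s\leq\ell)\]
has $L^p$ average over $Q$ at most
\begin{equation}\label{eqn:local}
C\Bigl(\fint_{KQ}|g|^p\Bigr)^{1/p}+C\Bigl(\fint_{T_{KQ}}|\nabla^mu|^2\Bigr)^{1/2}.
\end{equation}
If $g=0$, $p_1\leq r<\infty$ and $1/r>1/p_1-1/n$, then with $c=\fint_{W_Q}\nabla^{m-1}u$,
\begin{equation}\label{eqn:local:rough}
\Bigl(\fint_Q\NT_\ell(\nabla^{m-1}u-c)^r\Bigr)^{1/r}\leq C\ell\Bigl(\fint_{T_{KQ}}|\nabla^mu|^2\Bigr)^{1/2}.
\end{equation}
\end{thm}

\begin{proof}
Let $F=\nabla^mu$ and $K_1=2K_0$. Since $q<2$, the operator $\HL_q$ is bounded on $L^2$. By Theorem~\ref{thm:cauchy}(a) and Lemma~\ref{lem:rellich},
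\begin{equation}\label{eqn:L2}
\fint_R(\NT_{\ell(R)}F)^2\leq C\fint_{K_1R}|g|^2+C\fint_{T_{K_1R}}|F|^2
\end{equation}
for every cube $R$ with $K_1R\subset KQ$. In particular, $G=\NT_{2\ell}F$ lies in $L^2(2Q)$ if $K\geq2K_1$. Fix $\sigma$ with $2n/(n+1)<\sigma<2$. If $K_1R\subset2Q$, then \eqref{eqn:L2} and parts (a) and (b) of Lemma~\ref{lem:whitney} give
\[\Bigl(\fint_RG^2\Bigr)^{1/2}\leq C\Bigl(\fint_{K_1R}G^\sigma\Bigr)^{1/\sigma}+C\Bigl(\fint_{K_1R}|g|^2\Bigr)^{1/2}.\]
Lemma~\ref{lem:gehring}, together with \eqref{eqn:L2} for $R=2Q$, bounds the average of $\NT_\ell F$ by \eqref{eqn:local}. After increasing $K$, the same bound holds on $3Q$. The other two functions are then controlled by Lemma~\ref{lem:whitney}(c) and \eqref{eqn:trace}.

To prove \eqref{eqn:local:rough}, let $\ell=1$ and $x\in Q$. Let $Q_j$ be the cube centered at $x$ of side $2^{1-j}$. Apply the Poincar\'e inequality in each of the overlapping regions $\{[y,s]:y\in Q_j,\ 2^{-j-1}<s<2^{1-j}\}$, $j\geq0$. This gives
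\[\NT_1(\nabla^{m-1}u-c)(x)\leq C\sum_{j\geq0}2^{-j}\fint_{Q_j}\NT_1F.\]
By Young's inequality, the $j$th term has $L^r(Q)$ norm at most $C2^{-j(1+n/r-n/p_1)}\|\NT_1F\|_{L^{p_1}(3Q)}$. These bounds are summable.
\end{proof}

From now on we decrease $p_1$, if necessary, so that $n(1/2-1/p_1)<1/2$. We define $p_*$ by
\[\frac1{p_*}=\frac1{p_1'}+\frac1n,\qquad\text{so that}\qquad\frac n{n+1}<p_*<\frac{2n}{n+2}.\]

\subsection{Solutions with a nontangential bound}

If $p$ is small, then $\NT(\nabla^mu)\in L^p$ does not by itself imply that $u$ has locally finite energy. The next lemma supplies this where the data vanish.

\begin{lem}\label{lem:weak}
Let $p>p_*$ and $\ell(Q)=1$. Suppose that $Lu=0$ in $T_{10Q}$ and that $\E=\|\NT_2(\nabla^mu)\|_{L^p(6Q)}<\infty$. Then there is a polynomial $P$ with $\|u-P\|_{W^{m-1,2}(T_{2Q})}\leq C\E$. If $u$ has data $0$ on $2Q$, then also $\|\nabla^mu\|_{L^2(T_Q)}\leq C\E$.
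\end{lem}

\begin{proof}
We may assume that $p\leq p_1'$. Let $F=\nabla^mu$ and $\alpha=n(1/2-1/p_1)\in(0,1/2)$. Since $p>p_*$, Lemma~\ref{lem:whitney}(c) gives
\begin{equation}\label{eqn:mixed}
\|F(s)\|_{L^2(2Q)}\leq Cs^{-1-\alpha}\E,\qquad\int_0^2\|F(s)\|_{L^{p_1'}(2Q)}\,ds\leq C\E.
\end{equation}
Choose $P$ by the Poincar\'e inequality on the part of $T_{2Q}$ where $s>1$. Integrating downward, we have $\|\nabla^l(u-P)(s)\|_{L^2(2Q)}\leq Cs^{-\alpha}\E$ for $l\leq m-1$. This proves the first assertion.

Suppose that $u$ has data $0$. Let $\zeta$ be as in the proof of Lemma~\ref{lem:rellich}, and let $w=\zeta(u-P)$. For smooth $\varphi$ we have $a(w,\varphi)=\mathcal C_\zeta(u-P,\varphi)$. Since $\alpha<1/2$, the trace map sends $W^{1,2}(T_{2Q})$ into $L^{p_1}$ of each slice, uniformly in $s$. So by \eqref{eqn:mixed}, $|a(w,\varphi)|\leq C\E\|\varphi\|_{W^{m,2}(T_{2Q})}$. Subtracting a polynomial from $\varphi$, we obtain
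\begin{equation}\label{eqn:functional}
|a(w,\varphi)|\leq C\E\|\nabla^m\varphi\|_{L^2(T_{2Q})}\qquad\text{for smooth }\varphi.
\end{equation}

Let $H\in C_0^\infty(\Omega;\Sym^m)$, and let $z\in\dot W^{m,2}(\Omega)$ satisfy $a(z,\varphi)=\int\langle\nabla^m\varphi,H\rangle$ for all $\varphi\in\dot W^{m,2}(\Omega)$. Then $z$ has data $0$ on all small cubes. By Theorem~\ref{thm:local}, there is an $s_0>0$ such that $H=0$ for $s<2s_0$ and
\[\sup_{0<s<2s_0}\|\nabla^mz(s)\|_{L^{p_1}(3Q)}<\infty.\]
On the other hand, $\nabla^mw$ lies in $L^1_sL_x^{p_1'}$, and in $L^2$ away from the boundary. So $a(w,z)$ converges absolutely.

We evaluate it in two ways. First, $\tau_\delta w\in W^{m,2}(\Omega)$ is a legitimate test function for $z$. By continuity of translation in $L^1_sL_x^{p_1'}$ and in $L^2$, letting $\delta\to0$ gives $a(w,z)=\int\langle H,\nabla^mw\rangle$.

Second, if $\delta$ is small then $\tau_\delta z$ is a solution in a neighborhood of $\{0\leq s\leq s_0\}$. By \eqref{eqn:interior}, $\nabla^m\tau_\delta z$ and its $t$-derivative lie in $L^{p_1}_{loc}$ there. So the mollifications of $\nabla^m\tau_\delta z$ converge locally in $L^\infty_sL_x^{p_1}$ on that strip, and \eqref{eqn:functional} holds for $\varphi=\tau_\delta z$. As $\delta\to0$, $\nabla^m\tau_\delta z(s)\to\nabla^mz(s)$ boundedly in $L^{p_1}(2Q)$ for $0<s<s_0$. By dominated convergence, \eqref{eqn:functional} holds for $\varphi=z$.

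Thus $|\int\langle H,\nabla^mw\rangle|\leq C\E\|\nabla^mz\|_{L^2}\leq C\E\|H\|_{L^2}$, and so $\|\nabla^mw\|_{L^2}\leq C\E$.
\end{proof}

\section{The Neumann problem above a Lipschitz graph}\label{sec:graph}

We prove Theorem~\ref{thm:graph} for all $p$ with $p_*<p<p_1$. We begin with the estimates for variational solutions.

\subsection{The case $p\geq2$}

Let $g\in\DD$ and $2\leq p\leq p_1$. Multiply \eqref{eqn:local} by $|Q|^{1/p}$ and let $Q$ exhaust $\R^n$. Since $\nabla^mu_g\in L^2(\Omega)$, the last term tends to zero. Hence
\begin{equation}\label{eqn:global}
\|\NT(\nabla^mu_g)\|_{L^p}+\|\nabla\Tr u_g\|_{L^p}\leq C\|g\|_{L^p}.
\end{equation}

Let $h\in C_0^\infty$ and $v=u_{-\Div h}$. By self-adjointness,
\begin{equation}\label{eqn:dual}
\int_{\R^n}\langle\Tr v,g\rangle=a(u_g,v)=\int_{\R^n}\langle h,\nabla\Tr u_g\rangle\qquad\text{for all }g\in\DD.
\end{equation}
By \eqref{eqn:global}, $\Tr v$ differs by a constant from a function of $L^{p'}$ norm at most $C\|h\|_{L^{p'}}$. The constant does not depend on $p$, and we normalize $v$ so that it is zero. If $p<p_1$ then $p'>q_0$, and so Theorem~\ref{thm:cauchy}(b) gives
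\begin{equation}\label{eqn:global:rough}
\|\NT(\nabla^{m-1}v)\|_{L^{p'}}+\|\NT(s\nabla^mv)\|_{L^{p'}}\leq C\|h\|_{L^{p'}}.
\end{equation}

\subsection{The case $1<p<2$}

The sublinear operator $Th=\NT(\nabla^{m-1}v)$ extends by continuity to $L^2$. Let $r$ be as in \eqref{eqn:local:rough}, and suppose that $h\in C_0^\infty$ vanishes on $2KQ$. The constant $c$ in \eqref{eqn:local:rough} satisfies $|c|\leq\inf_QTh$. By Lemma~\ref{lem:whitney}(b), \eqref{eqn:local:rough}, Lemma~\ref{lem:cacc} and Lemma~\ref{lem:whitney}(a),
\begin{align*}
\Bigl(\fint_Q(Th)^r\Bigr)^{1/r}
&\leq C\fint_{3Q}Th+C\ell(Q)\Bigl(\fint_{T_{KQ}}|\nabla^mv|^2\Bigr)^{1/2}\\
&\leq C\fint_{3Q}Th+C\Bigl(\fint_{T_{2KQ}}|\nabla^{m-1}v|^2\Bigr)^{1/2}
\leq C\Bigl(\fint_{2KQ}(Th)^2\Bigr)^{1/2}.
\end{align*}
By approximation and Fatou's lemma, the same is true of every $h\in L^2$ that vanishes on $4KQ$. By Lemma~\ref{lem:shen}, $T$ is bounded on $L^{p'}$ whenever $\max(1,p_*)<p<2$.

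Fix such a $p$. By \eqref{eqn:trace}, $\|\Tr v\|_{L^{p'}}\leq C\|h\|_{L^{p'}}$, and \eqref{eqn:global:rough} follows as before. By \eqref{eqn:dual}, $\|\nabla\Tr u_g\|_{L^p}\leq C\|g\|_{L^p}$. Since $p_1\leq p_0$, there is a $q<p$ that satisfies \eqref{eqn:q}. Therefore \eqref{eqn:pointwise} gives \eqref{eqn:global}.

\subsection{The case $p\leq1$}

Let $p_*<p\leq1$ and let $g$ be an $H^p$ atom. By scaling, we may assume that $g$ is supported in a unit cube $Q$, has mean zero, and satisfies $|g|\leq1$. Let $F=\nabla^mu_g$. We claim that for large $R$,
\begin{equation}\label{eqn:tail}
\|F\|_{L^2(\Omega\setminus T_{RQ})}\leq CR^{n/p_1-(n+1)/2}=CR^{(n+1)/2-n/p_*}.
\end{equation}
Let $H\in L^2(\Omega)$ vanish in $T_{RQ}$, and let $z$ be defined from $H$ as in the proof of Lemma~\ref{lem:weak}. Then $z$ has data $0$ on $RQ$. By the Poincar\'e inequality and Theorem~\ref{thm:local} on the cube $(R/K)Q$,
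\[\Bigl|\int_\Omega\langle H,F\rangle\Bigr|=\Bigl|\int_Q\langle\Tr z,g\rangle\Bigr|\leq C\|\nabla\Tr z\|_{L^{p_1}(Q)}\leq CR^{n/p_1-(n+1)/2}\|H\|_{L^2}.\]
This proves \eqref{eqn:tail}.

Cover $2RQ\setminus RQ$ by a bounded number of cubes of side $R/(4K)$. On each of them, Theorem~\ref{thm:local} and \eqref{eqn:tail} control $\NT_{R/(4K)}F$. The larger Whitney regions lie outside $T_{(R/4K)Q}$, and so are controlled by \eqref{eqn:tail} directly. Thus
\[\Bigl(\fint_{2RQ\setminus RQ}(\NT F)^2\Bigr)^{1/2}\leq CR^{-n/p_*},\qquad\text{and so}\qquad\int_{2RQ\setminus RQ}(\NT F)^p\leq CR^{n-np/p_*}.\]
These bounds are summable over dyadic $R$. Near $Q$ we use \eqref{eqn:global} with exponent $2$. We conclude that $\|\NT F\|_{L^p}\leq C$.

\subsection{Existence and uniqueness}

Let $g\in H^p$. If $p>1$, approximate $g$ by elements $g_k$ of $\DD$. If $p\leq1$, let $g_k$ be the partial sums of an atomic decomposition. By the estimates above, $\|\NT(\nabla^mu_{g_k}-\nabla^mu_{g_l})\|_{L^p}\to0$. So $\nabla^mu_{g_k}$ converges in $L^2_{loc}(\Omega)$, and by Lemma~\ref{lem:whitney}(a) in $L^1(T_Q)$ for every $Q$. The limit is $\nabla^mu$ for a solution $u$ to \eqref{eqn:N}.

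Suppose that $\Neu u\ni0$ and $\NT(\nabla^mu)\in L^p$. By Lemma~\ref{lem:weak} and scaling, $(\fint_{T_Q}|\nabla^mu|^2)^{1/2}\leq C_u|Q|^{-1/p}$ for every $Q$. By Theorem~\ref{thm:local},
\[\|\NT_{\ell(Q)}(\nabla^mu)\|_{L^{p_1}(Q)}\leq C_u|Q|^{1/p_1-1/p}.\]
Letting $Q$ exhaust $\R^n$, we see that $\nabla^mu=0$. This proves part (a).

For part (b), approximate $h$ in $L^{p'}$ by test functions $h_k$, with variational solutions $v_k$. By \eqref{eqn:global:rough}, $\nabla^{m-1}v_k$ converges to $\nabla^{m-1}v$ for a solution $v$ that satisfies the desired estimate. Moreover, $s\nabla^mv_k\to s\nabla^mv$ in each $L^1(T_Q)$. It remains to verify \eqref{eqn:pv}. It holds for $v_k$, so it suffices to show that
\begin{equation}\label{eqn:uniform}
\Bigl|\int_\Omega\theta_\delta\langle\nabla^m\varphi,A\nabla^mv\rangle\Bigr|\leq C_\varphi\|h\|_{L^{p'}},\qquad\theta_\delta=\Bigl(1-\frac{\dist(\,\cdot\,,\partial\Omega)}\delta\Bigr)_+,
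\end{equation}
for $h\in C_0^\infty$, uniformly in $0<\delta\leq1$.

Divide $\R^n$ into cubes $R$ of side $\delta$. After rescaling by $\delta$, the function $\mathbf 1_R(x)\theta_\delta A\nabla^m\varphi$ is a multiple, bounded by $C_\varphi$, of an admissible function. By Lemma~\ref{lem:green}(b), its contribution is at most $C_\varphi\delta^n\inf_R\HL_{q_0}(|h|+|\Tr v|)$. Summing over the cubes that meet the projection of $\supp\varphi$ gives \eqref{eqn:uniform}. The proof of Theorem~\ref{thm:graph} is complete.

\section{The Neumann problem in bounded domains}\label{sec:bounded}

We now prove Theorem~\ref{thm:bounded}. By compactness, finitely many graph pairs describe $(\Omega,A)$ near $\partial\Omega$, and we may choose a common $p_1$. Let $\max(1,p_*)<p<p_1$. Fix $r_0>0$ so small that a large multiple of each ball $B(X_0,r_0)$, $X_0\in\partial\Omega$, lies in a single chart. Constants may now depend on $\Omega$ and the charts.

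If $\Neu u\ni0$ and $\NT(\nabla^mu)\in L^p$, then Lemma~\ref{lem:weak}, applied in each chart, shows that $u\in W^{m,2}(\Omega)$. By coercivity, $\nabla^mu=0$. This proves uniqueness.

For existence in part (a), it suffices by density to estimate the variational solution $u$ with bounded data $g$ of mean zero. By a partition of unity, $g=g_0+\sum_ig_i$, where all terms have mean zero, $\|g_0\|_{L^\infty}\leq C\|g\|_{L^1}$, and each $g_i$ is supported in a ball of radius $r_0$ with $\|g_i\|_{L^p}\leq C\|g\|_{L^p}$. The solution with data $g_0$ is controlled by the energy estimate and Theorem~\ref{thm:local}. So we may assume that $g$ is supported in $B_1$, where $B_k=B(X_0,kr_0)$.

Let $\tilde u$ be the variational solution, with the same data, for the corresponding graph pair. By Theorem~\ref{thm:graph}, $\|\NT(\nabla^m\tilde u)\|_{L^p}\leq C\|g\|_{L^p}$. Since the data vanish outside $B_1$, Lemma~\ref{lem:weak} gives a polynomial $P$ with
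\begin{equation}\label{eqn:off}
\|\tilde u-P\|_{W^{m-1,2}(\Omega\cap B_5)}+\|\nabla^m\tilde u\|_{L^2(\Omega\cap B_5\setminus B_2)}\leq C\|g\|_{L^p}.
\end{equation}
Let $\eta\in C_0^\infty(B_5)$ equal $1$ in $B_4$, and let $w=u-\eta(\tilde u-P)$. Then
\[a(w,\varphi)=-\mathcal C_\eta(\tilde u-P,\varphi)\qquad\text{for all }\varphi\in W^{m,2}(\Omega).\]
Take $\varphi$ to be $w$ minus a polynomial. By \eqref{eqn:off} and the Poincar\'e inequality, $\|\nabla^mw\|_{L^2(\Omega)}\leq C\|g\|_{L^p}$.

In $B_4$ we have $\nabla^mu=\nabla^m\tilde u+\nabla^mw$, and $w$ has data $0$. Outside $B_2$, the function $u$ itself has data $0$, and $\|\nabla^mu\|_{L^2(\Omega\setminus B_2)}\leq C\|g\|_{L^p}$. Apply Theorem~\ref{thm:local} on small cubes, to $w$ in the first region and to $u$ in the second. This bounds the truncated maximal functions of $\nabla^mu$ along all of $\partial\Omega$. On compact subsets of $\Omega$ we use the bounds on $\tilde u$ and $w$. Part (a) follows.

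For part (b), we may assume by a partition of unity that $h$ is supported in $B_1$. Suppose first that it is smooth in the coordinates of the chart, and let $\tilde v$ be the graph solution. We have $p'>p_1'>2n/(n+1)$. So \eqref{eqn:global:rough} and Lemmas~\ref{lem:whitney}(a) and~\ref{lem:cacc} give \eqref{eqn:off} for $\tilde v$, with $\deg P\leq m-2$ and with $\|h\|_{L^{p'}}$ on the right. As above, the variational solution is $v=\eta(\tilde v-P)+w$, and we may normalize it so that $\|w\|_{W^{m,2}(\Omega)}\leq C\|h\|_{L^{p'}}$.

We now argue as in part (a), using \eqref{eqn:local:rough}, and obtain $\|\NT(\nabla^{m-1}v)\|_{L^{p'}}\leq C\|h\|_{L^{p'}}$. Finally, $\nabla^mv-\eta\nabla^m\tilde v$ has $L^2$ norm at most $C\|h\|_{L^{p'}}$. So \eqref{eqn:uniform} remains valid, with $\eta\nabla^m\varphi$ used in its proof, and we may pass to general $h$ as before.

\section{Counterexamples}\label{sec:examples}

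In this section $\Omega=\R^{n+1}_+$ and $N=1$.

\subsection{An obstruction to solvability}

\begin{lem}\label{lem:obstruction}
Let $A$ be bounded and self-adjoint, and let $n/(n+1)<p<\infty$. Suppose that $V\in W^{m,2}_{loc}(\overline\Omega\setminus\{0\})$ is homogeneous of degree $\kappa=m-n-1+n/p$ and smooth near $\partial\Omega\setminus\{0\}$, and that $\Tr V$ is not constant. Suppose also that $a(V,\varphi)=0$ for every smooth $\varphi$ that vanishes near $0$ and is a polynomial near infinity. Then there is a $g\in\DD$ such that no solution with $\Neu u\ni g$ has $\NT(\nabla^mu)\in L^p$.
\end{lem}

\begin{proof}
Choose $g\in\DD$, supported away from $0$, with $\int\langle\Tr V,g\rangle\neq0$, and suppose that $u$ is such a solution. Let $\eta_r=\eta(\cdot/r)$, where $\eta$ is smooth, $\eta=0$ in $B(0,1)$, and $\eta=1$ outside $B(0,2)$. Let $Q_r$ be the cube centered at $0$ of side $8r$. Choose a polynomial $P_r$ by the Poincar\'e inequality on the upper half of $T_{Q_r}$.

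Let $r$ be small and $R$ large. Test the equation for $u$ with $(\eta_r-\eta_R)V$, and the equation for $V$ with $\eta_r(u-P_r)-\eta_R(u-P_R)$. Both tests are justified by approximation: on the supports involved, $V$ is smooth and $u\in W^{m,1}$ near the boundary, while both lie in $W^{m,2}$ away from it. Subtracting, we find that
\[\int_{\R^n}\langle\Tr V,g\rangle=\mathcal C_{\eta_R}(u-P_R,V)-\mathcal C_{\eta_r}(u-P_r,V).\]
Fix $\sigma$ with $n/(n+1)<\sigma<p$. Use Lemma~\ref{lem:whitney}(a) with exponent $1$ near the boundary, and the definition of $\NT$ away from it. By homogeneity,
\[|\mathcal C_{\eta_r}(u-P_r,V)|\leq C_Vr^{n+1+\kappa-m}\Bigl(\fint_{Q_r}\NT(\nabla^mu)^\sigma\Bigr)^{1/\sigma}.\]
Here $n+1+\kappa-m=n/p$. Since $\NT(\nabla^mu)\in L^p$ and $\sigma<p$, the right side tends to zero both as $r\to0$ and as $r\to\infty$. This contradicts the choice of $g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}(a)}

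The construction is in the spirit of the irregular solutions of De Giorgi \cite{DG68} and Maz'ya \cite{Maz68}. Write $n/p=n/2+1+\gamma$, so that $0<\gamma<1/2$. Let
\[\kappa=m-n/2+\gamma,\qquad\kappa^*=m-n/2-\gamma.\]
Neither is an integer. Let $F=\nabla^m|x|^\kappa$ and $F^*=\nabla^m|x|^{\kappa^*}$. At $x=e_1$, the ratio of $\partial_1^m|x|^\kappa$ to $\partial_1^{m-2}\partial_2^2|x|^\kappa$ is $\kappa-1$. By rotation invariance, $F$ and $F^*$ are linearly independent at every $x\neq0$. Let $G\neq0$ be the component of $F$ orthogonal to $F^*$.

By symmetry and homogeneity, $\Div^mG=c|x|^{\kappa-2m}$ in $\R^n\setminus\{0\}$. Test this identity with $|x|^{\kappa^*}\chi(R^{-1}\log|x|)$, where $\chi\in C_0^\infty(\R)$ and $\int\chi=1$. Since $\kappa+\kappa^*-2m=-n$, the right side gives a nonzero multiple of $cR$. Since $\langle G,F^*\rangle=0$, the left side stays bounded as $R\to\infty$. So $c=0$. The distribution $\Div^mG$ is then supported at $0$ and homogeneous of noninteger degree, and hence vanishes.

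Define
\[A=I-\frac{F\otimes F}{|F|^2}+\frac{G\otimes G}{|G|^2}.\]
Because $\langle G,F\rangle=|G|^2>0$, the matrix $A$ is positive definite and $AF=G$. It is real, symmetric, homogeneous of degree zero and continuous on the sphere, and so is uniformly positive definite. The function $V(x,t)=|x|^\kappa$ lies in $W^{m,2}_{loc}$, and $a(V,\varphi)=\int_0^\infty\int_{\R^n}\langle\nabla_x^m\varphi,G\rangle\,dx\,dt=0$. Lemma~\ref{lem:obstruction} applies.

\subsection{Proof of Theorem~\ref{thm:sharp}(b) and (c)}

We begin with singular solutions for a free plate in a sector. These are classical; see \cite{Wil52}, and \cite{Ver05} for the biharmonic problem in planar Lipschitz domains. We then transfer them to the half plane by a reflection.

Let $\pi<\omega<2\pi$, $S=\{re^{i\theta}:|\theta|<\omega/2\}$ and $S_+=S\cap\{\theta>0\}$. For $\beta>-1/2$, consider the form
\[b(u,\varphi)=\int_S u_{zz}\overline{\varphi_{zz}}+u_{\bar z\bar z}\overline{\varphi_{\bar z\bar z}}+2\beta\,u_{z\bar z}\overline{\varphi_{z\bar z}}.\]
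Its coefficients are real and symmetric, and are positive definite if $\beta>0$.

It is also coercive on $S_+$ if $-\beta_0<\beta<0$, for some $\beta_0\in(0,1/2)$ independent of $\omega$. Indeed, $\partial_zu_{z\bar z}=\partial_{\bar z}u_{zz}$ and $\partial_{\bar z}u_{z\bar z}=\partial_zu_{\bar z\bar z}$. The Ne\v{c}as inequality $\inf_c\|F-c\|_{L^2}\leq C\|\nabla F\|_{W^{-1,2}}$, applied on larger and larger squares, gives
\[\|u_{z\bar z}\|_{L^2}\leq C\|u_{zz}\|_{L^2}+C\|u_{\bar z\bar z}\|_{L^2}\]
on a quadrant whenever $\nabla^2u\in L^2$. The sector $S_+$ is a union of two quadrants.

Let $\mu=1-1/p$. We choose $\beta$ and $\omega$ so that
\begin{equation}\label{eqn:root}
\mu\sin\omega+(1+2\beta)\sin\mu\omega=0.
\end{equation}
In case (b) we have $1/2<|\mu|<1$. Take $\beta=1$. The left side has opposite signs at $\omega=\pi$ and $\omega=2\pi$, so a root exists. In case (c) we have $\mu=1/2$. Take $\beta\in(-\beta_0,0)$ and $\cos(\omega/2)=-(1+2\beta)$.

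Let $c=\mu\cos\omega-(1+2\beta)\cos\mu\omega$, and define
\[f=iz^{-\mu},\qquad k=\frac{ic\,z^{1-\mu}}{1-\mu},\qquad v=\re(\bar zf+k),\qquad\Theta=z\overline{f'}+\overline{k'}-(1+2\beta)f.\]
Then $v$ is odd in $\theta$ and homogeneous of degree $1/p$. Also
\[\Theta=i\bar z^{-\mu}\bigl(\mu e^{2i\theta}-c-(1+2\beta)e^{-2i\mu\theta}\bigr),\]
which vanishes on $\partial S\setminus\{0\}$ by \eqref{eqn:root}. Direct computation gives $\Theta_{\bar z}=2v_{\bar z\bar z}$ and $\re\Theta_z=-2\beta v_{z\bar z}$. Thus if $\varphi$ is real and $\psi=\varphi_z$, then
\[b(v,\varphi)=\re\int_S\Theta_{\bar z}\psi_z-\Theta_z\psi_{\bar z}.\]
The integrand is a Jacobian and $\Theta=0$ on the boundary. So $b(v,\varphi)=0$ whenever $\varphi\in W^{2,2}_{loc}(\overline S)$ vanishes near $0$ and is affine near infinity. Moreover, $v_{\bar z}=(1+\beta)f\neq0$ on $\partial S\setminus\{0\}$.

Map $S_+$ linearly onto the quadrant $\{x>0,\ t>0\}$, taking the ray $\theta=0$ to the $t$-axis. Transfer the form by this map, and extend it to $x<0$ by reflection in the $t$-axis. The resulting coefficients $A$ are constant for $x>0$ and for $x<0$, and so are $t$-independent. In case (b) they are positive definite. In case (c) the form is coercive on each of the two quadrants, and hence on $\R^2_+$.

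Transfer $v$ by the same map, and let $V$ be its odd extension in $x$. It lies in $W^{2,2}_{loc}(\overline\Omega\setminus\{0\})$, because $v=0$ on the ray $\theta=0$. Let $\varphi$ be as in Lemma~\ref{lem:obstruction}. By symmetry, $a(V,\varphi)$ depends only on the odd part of $\varphi$. Pull that part back to $S_+$ and extend it oddly to a function $\tilde\varphi\in W^{2,2}_{loc}(\overline S)$. Then $a(V,\varphi)=b(v,\tilde\varphi)=0$. Finally, $\Tr V$ is nonzero and homogeneous of degree $-\mu\neq0$, so it is not constant. Lemma~\ref{lem:obstruction} completes the proof.

\end{document}
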